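\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,array,geometry,hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Int}{int}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\title{Symplectic ball packings of complete intersection threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that volume is the only obstruction to symplectic ball packings of the quintic threefold, of the intersection of a quadric and a quartic in $\PP^5$, and of every complete intersection threefold of general type.
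\end{abstract}

\section*{Introduction}

We study symplectic embeddings of disjoint balls into smooth complete intersections of complex dimension three. Such embeddings preserve volume, and Gromov \cite{Gr} found further obstructions coming from holomorphic spheres. One says that the ball packings of a closed symplectic manifold are \emph{unobstructed} if every finite collection of closed balls of smaller total volume embeds into it.

McDuff and Polterovich \cite{MP} related packings to K\"ahler classes on blowups. In that way Latschev, McDuff and Schlenk \cite{LMS} filled four-dimensional tori by a ball, and Entov and Verbitsky \cite{EV} proved that the packings of K\"ahler tori and of irreducible hyperk\"ahler manifolds are unobstructed. The proof in \cite{EV} deforms the complex structure to a non-algebraic one, with no proper subvarieties of positive dimension through a very general point. This is impossible when $h^{2,0}=0$, and so the following question was left open.

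\begin{quote}
\emph{Are the ball packings of the quintic threefold, and of other non-uniruled complete intersection threefolds, unobstructed?}
\end{quote}

For these manifolds full packings were known only with small balls. Buse and Hind \cite{BH}, extending a theorem of Biran \cite{Bi}, filled any closed rational symplectic manifold by sufficiently many equal balls. Using toric degenerations, Kaveh \cite{Ka} filled a projective manifold of degree $d$ by $d$ equal balls, and Ito \cite{It} estimated Seshadri constants of complete intersections. Seshadri constants cannot answer the question for the quintic even for one ball (see Remark~\ref{rem:seshadri}).

Recently OpenAI \cite{OA} solved the packing problem for a ball of dimension at least six, confirming a conjecture of Siegel and Yao \cite{SY}. The main tool there packs a bundle of toric domains over a surface of positive genus, and it is applied to normal bundles of curves. To use this tool one needs a bundle that carries all the volume and whose fibre is as wide as the largest ball. We obtain such bundles from singular degenerations with an action of a two-dimensional torus.

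Theorem~\ref{thm:main} answers the question positively for all multidegrees but three. For those three it covers the balls of capacity less than $2$, and hence all packings by two or more equal balls. Section~\ref{sec:applications} contains some consequences.

\tableofcontents

\section{A statement of the main result.}\label{sec:claim}

\begin{mydef}
The space $\CC^m$ carries the standard symplectic form $\omega_0$. Put
\[
B(c)=\{z\in\CC^3:\pi|z|^2\le c\},\qquad D(c)=\{z\in\CC:\pi|z|^2\le c\}.
\]
The ball $B(c)$ has \emph{capacity} $c$ and volume $c^3/6$. An \emph{embedding} of a compact set is a symplectic embedding of some neighbourhood of it. The \emph{Gromov width} of a symplectic $6$-manifold is the supremum of all $c$ such that $B(c)$ embeds into it.
\end{mydef}

\begin{mydef}
A \emph{threefold of type} $(d_1,\ldots,d_{N-3})$ is a smooth complete intersection $X\subset\PP^N$ of hypersurfaces of degrees $d_i\ge2$. Its degree is $d=\prod d_i$. We equip $X$ with the Fubini--Study form $\omega$ for which a line has area $1$, so $X$ has volume $d/6$.
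\end{mydef}

By Moser's theorem \cite{Mo} the symplectic manifold $X$ depends only on the type. It is Fano, Calabi--Yau or of general type according as $\sum(d_i-1)$ is less than, equal to or greater than $4$. The Calabi--Yau types are $(5)$, $(4,2)$ and the three types
\begin{equation}\label{eq:exceptional}
(3,3),\qquad(3,2,2),\qquad(2,2,2,2).
\end{equation}

\begin{thm}\label{thm:main}
Let $X$ be a smooth complete intersection threefold of degree $d$ which is not Fano, and let $c_1,\ldots,c_n$ be positive real numbers.
\begin{enumerate}
\item Suppose that $X$ is a quintic, or has type $(4,2)$, or is of general type. Then $B(c_1)\sqcup\dots\sqcup B(c_n)$ embeds into $X$ if and only if
\[
c_1^3+\dots+c_n^3<d.
\]
\item For the types \eqref{eq:exceptional} the same is true provided that all $c_i<2$.
\end{enumerate}
\end{thm}

The proof uses degenerations of the following kind.

\begin{mydef}\label{def:degeneration}
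A \emph{degeneration of positive genus} of type $(d_1,\ldots,d_{N-3})$ is a scheme $X_0\subset\PP^N$ given by forms $F_1,\ldots,F_{N-3}$ of these degrees in $y_0,\ldots,y_N$, together with weights $w_0,\ldots,w_N\in\ZZ^2$ of the variables, such that
\begin{description}
\item[(a)] $w_0=(0,0)$, $w_1=(1,0)$, $w_2=(0,1)$, and every $F_i$ is homogeneous for the weights;
\item[(b)] $X_0$ meets every coordinate hyperplane in dimension at most $2$;
\item[(c)] the equations $F_i(1,1,1,y_3,\ldots,y_N)=0$ cut out transversally a connected curve $C\subset(\CC^*)^{N-2}$, and the smooth completion of $C$ has positive genus.
\end{description}
Let $\Delta\subset\RR^2$ be the convex hull of the weights. Denote by $a$ the length of the longest horizontal chord of $\Delta$, and by $b$ the height of $\Delta$. The \emph{size} of $X_0$ is $\min(a,b)$.
\end{mydef}

No condition is imposed on the singularities of $X_0$ along the coordinate hyperplanes.

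\begin{thm}\label{thm:criterion}
Suppose that the type of $X$ admits a degeneration of positive genus whose size is greater than all the $c_i$. If $\sum c_i^3<d$, then $B(c_1)\sqcup\dots\sqcup B(c_n)$ embeds into $X$.
\end{thm}

\section{A proof of the main result.}\label{sec:proof}

\subsection*{An outline of the proof}
Let $X_0^\circ$ be the part of $X_0$ where no coordinate vanishes.
\begin{description}
\item[(i)] Compact subsets of $X_0^\circ$ embed into $X$, and $X_0^\circ$ has the same volume as $X$.
\item[(ii)] $X_0^\circ$ is described by a concave function on $\Delta$, the area of the reduced curve.
\item[(iii)] Two rearrangements of this function give, with no loss of volume, a bundle of toric domains in $\CC^2$ over a punctured torus. The fibre has axes $a$ and $b$.
\item[(iv)] Balls of capacity less than $\min(a,b)$ pack this bundle subject only to the volume constraint.
\item[(v)] The types in Theorem~\ref{thm:main}(1) have degenerations of size at least $d^{1/3}$.
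\end{description}
Step (iv) is the method of \cite{OA}. We prove the version that we need in Section~\ref{sec:packing}, so the argument does not depend on that preprint.

\subsection*{Notation}
Let $(\Sigma,\sigma)$ be the Liouville completion of a torus with one hole. Thus $\Sigma$ is a once-punctured torus with an area form, and the complement of a compact skeleton of area zero is the cylinder $(0,\infty)\times\RR/\ZZ$, with coordinates $(\rho,t)$ and $\sigma=\dd\rho\wedge\dd t$. Put $\rho=0$ on the skeleton. For $\delta>0$ the surface $\Sigma_\delta=\{\rho\le\delta\}$ is compact and has genus one, one boundary circle and area $\delta$. For a continuous function $H$ on a symplectic manifold $V$ put
\[
M(V,H)=\{(s,x)\in\Sigma\times V:\rho(s)<H(x)\},
\]
with the product form.

Let $\TT=(\RR/\ZZ)^2$. On $\RR^2\times\TT$ we use coordinates $(p,\theta)$ and the form $\dd p\wedge\dd\theta=\sum\dd p_k\wedge\dd\theta_k$. On $\CC^2$ put $\mu(z)=(\pi|z_1|^2,\pi|z_2|^2)$. A convex body $\Omega\subset\RR_{\ge0}^2$ is a \emph{corner} if together with any point $(r_1,r_2)$ it contains $[0,r_1]\times[0,r_2]$. The corresponding open toric domain is
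\[
V_\Omega=\bigcup_{0<\lambda<1}\mu^{-1}(\lambda\Omega)\subset\CC^2 .
\]
Functions of $p$ are regarded as functions on $\RR^2\times\TT$, and functions on $\Omega$ as functions on $V_\Omega$.

\begin{lem}\label{lem:transport}
The volume of $X_0^\circ$ is $d/6$, and every compact subset of $X_0^\circ$ embeds into $X$.
\end{lem}
\begin{proof}
By (a) the map
\begin{equation}\label{eq:param}
C\times(\CC^*)^2\to X_0^\circ,\qquad(s,\tau)\mapsto\bigl(y_0(s)\tau^{w_0}:\ldots:y_N(s)\tau^{w_N}\bigr),
\end{equation}
where $y_0=y_1=y_2=1$ on $C$, is an isomorphism. By (c) the equations $F_i$ are transversal along $X_0^\circ$. Every component of $X_0$ has dimension at least $3$, so by (b) it meets $X_0^\circ$. Hence $X_0$ is a generically reduced complete intersection of degree $d$, and $\int_{X_0^\circ}\omega^3=d$.

Let $G_i$ be the equations of $X$, and put $X_t=\{F_i+tG_i=0\}$ for real $t$. For all but finitely many $t$ this is a smooth complete intersection, so it is symplectomorphic to $X$. Near $X_0^\circ$ the total space of the family is a manifold, $t$ is a submersion, and $\omega$ is a closed form which is nondegenerate on the fibres. Its kernel defines a symplectic parallel transport. On a relatively compact open subset of $X_0^\circ$ this transport is defined for all small $t$.
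\end{proof}

\begin{prop}\label{prop:area}
There is a continuous concave function $A\ge0$ on $\Delta$ with $6\int_\Delta A=d$, such that every compact subset of $M(\Int\Delta\times\TT,A)$ embeds into $X_0^\circ$.
\end{prop}

In algebraic terms $A$ is the degree of a divisorial polytope of Ilten and S\"u\ss\ \cite{IS}.

\begin{proof}
In \eqref{eq:param} write $\tau_k=\exp(\xi_k/2+2\pi i\theta_k)$, and normalize $\dd^c$ by $\dd^c\xi_k=\dd\theta_k$. Then $\omega=\dd\dd^c\varphi$, where
\[
\varphi(s,\xi)=\log\sum_j|y_j(s)|^2e^{\langle w_j,\xi\rangle}.
\]
For fixed $s$ the map $\xi\mapsto p=\partial\varphi/\partial\xi$ is a diffeomorphism of $\RR^2$ onto $\Int\Delta$ (see \cite[Section 4.2]{Fu}). So $(s,p,\theta)$ are coordinates on $X_0^\circ\cong C\times\Int\Delta\times\TT$. Consider the following functions and forms on $C$, depending on $p$:
\[
\Phi_p(s)=\min_\xi\bigl(\varphi(s,\xi)-\langle p,\xi\rangle\bigr),\qquad\alpha_p=\dd^c\Phi_p,\qquad\sigma_p=\dd\dd^c\Phi_p .
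\]
We have $\dd^c\varphi=\langle p,\dd\theta\rangle+\alpha_p$, and therefore $\omega^3=6\,\sigma_p\wedge\dd p_1\wedge\dd\theta_1\wedge\dd p_2\wedge\dd\theta_2$. Thus $\sigma_p$ is an area form, and the function $A(p)=\int_C\sigma_p$ satisfies $6\int A=d$.

Let $\Pi_p$ be the set of probability vectors $(m_0,\ldots,m_N)$ with $\sum m_jw_j=p$. By Jensen's inequality
\[
\Phi_p(s)=\max_{m\in\Pi_p}\sum_jm_j\bigl(\log|y_j(s)|^2-\log m_j\bigr);
\]
the maximum is attained when $m_j$ is proportional to $|y_j|^2e^{\langle w_j,\xi\rangle}$ for the minimizing $\xi$. Hence near a puncture $Q$ of $C$ with local parameter $\zeta$ we have $\Phi_p=\nu_Q(p)\log|\zeta|^{-2}+O(1)$, where $\nu_Q$ is defined below. The mean of $\Phi_p$ over a circle $|\zeta|=\mathrm{const}$ is a convex function of $\log|\zeta|^{-2}$, so its derivative tends to $\nu_Q(p)$. Stokes' formula gives
\begin{equation}\label{eq:area}
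A(p)=\sum_Q\nu_Q(p),\qquad\nu_Q(p)=\max_{m\in\Pi_p}\Bigl(-\sum_jm_j\ord_Qy_j\Bigr).
\end{equation}
Each $\nu_Q$ is a concave piecewise linear function on $\Delta$, and so is $A$.

A compact subset of $M(\Int\Delta\times\TT,A)$ lies in $M(\Delta'\times\TT,A-\eps)$ for some $\eps>0$ and some open convex $\Delta'\Subset\Int\Delta$. Remove from the completion of $C$ a graph that contains the punctures and whose complement is a once-punctured torus, and exhaust this complement by compact surfaces. By Dini's theorem we get a compact surface $S\subset C$ of genus one with one boundary circle, such that $A'(p)=\int_S\sigma_p>A(p)-\eps$ on $\Delta'$. It suffices to identify $\Int S\times\Delta'\times\TT$ with $M(\Delta'\times\TT,A')$.

Moser's theorem for surfaces with boundary \cite{Mo,Ba} gives diffeomorphisms $j_p:\Sigma_{A'(p)}\to S$, smooth in $p$, with $j_p^*\sigma_p=\sigma$. Fix a primitive $\alpha$ of $\sigma$, a number $0<\delta<\inf_{\Delta'}A'$, and closed forms $\beta_1,\beta_2$ supported in $\Sigma_\delta$ which give a basis of $H^1(\Sigma,\RR)$. The form $j_p^*\alpha_p-\alpha$ is closed. So it is the sum of a form $\beta_p=\kappa_1(p)\beta_1+\kappa_2(p)\beta_2$ and the differential of a function, which may be chosen smooth in $p$. Therefore the pullback of $\dd^c\varphi$ under $(s,p,\theta)\mapsto(j_p(s),p,\theta)$ equals, up to an exact form,
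\[
\langle p,\dd\theta\rangle+\alpha+\beta_p+\langle g(s,p),\dd p\rangle
\]
for some smooth $\RR^2$-valued function $g$. Taking $\theta-g$ as the new angle coordinate, we bring $\omega$ to the form $\omega_1$, where
\[
\omega_\lambda=\dd p\wedge\dd\theta+\sigma+\lambda\,(\dd\kappa_1\wedge\beta_1+\dd\kappa_2\wedge\beta_2).
\]
All the forms $\omega_\lambda$ have the same cube, so they are symplectic. The Moser field $Y$ given by $\iota_Y\omega_\lambda=-\beta_p$ vanishes for $\rho>\delta$. Evaluating this equation on $\partial/\partial\theta_k$ we see that $Y$ preserves $p$. So its flow is defined on all of $M(\Delta'\times\TT,A')$ and identifies $\omega_1$ with the product form.
\end{proof}

The next three propositions are proved in Sections~\ref{sec:rearrangement}, \ref{sec:packing} and~\ref{sec:answer} respectively.

\begin{prop}\label{prop:corner}
There are a corner $\Omega$ containing $(a,0)$ and $(0,b)$, and a continuous concave function $A^*\ge0$ on $\Omega$ with $A^*(0)>0$ and $\int_\Omega A^*=\int_\Delta A$, such that every compact subset of $M(V_\Omega,A^*)$ embeds into $M(\Int\Delta\times\TT,A)$.
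\end{prop}

\begin{prop}[cf.\ {\cite[Sections 2 and 3]{OA}}]\label{prop:packing}
Let $\Omega$ be a corner containing $(a,0)$ and $(0,b)$, and let $A^*\ge0$ be a continuous concave function on $\Omega$ with $A^*(0)>0$. If all $c_i<\min(a,b)$ and $\sum c_i^3<6\int_\Omega A^*$, then $\bigsqcup B(c_i)$ embeds into $M(V_\Omega,A^*)$.
\end{prop}

\begin{prop}\label{prop:existence}
Every type with $\sum(d_i-1)\ge4$, other than \eqref{eq:exceptional}, has a degeneration of positive genus of size at least $d^{1/3}$. The types \eqref{eq:exceptional} have degenerations of positive genus of size $2$.
\end{prop}

\begin{proof}[Proof of \ref{thm:criterion} and \ref{thm:main}]
To get Theorem~\ref{thm:criterion}, compose the embeddings of \ref{prop:packing}, \ref{prop:corner}, \ref{prop:area} and \ref{lem:transport}. This is possible because at each step the image of the balls is compact.

In Theorem~\ref{thm:main} the inequality $\sum c_i^3<d$ is necessary, since a neighbourhood of the balls embeds. It implies that all $c_i<d^{1/3}$. So sufficiency follows from \ref{thm:criterion} and \ref{prop:existence}.
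\end{proof}

\section{Rearrangements of convex functions}\label{sec:rearrangement}

Let $f$ be a continuous convex function on a convex body $\Omega\subset\RR^2$. For $y$ in the projection of $\Omega$ to the second axis, let $\Omega_y=\{r:(r,y)\in\Omega\}$, and let $\ell(y)$ be the length of this segment. The endpoints of $\Omega_y$ are continuous in $y$, and $\ell$ is concave. Put $R_1\Omega=\{(t,y):0\le t\le\ell(y)\}$, and define on this body
\[
R_1f(t,y)=\min_{[r,r+t]\subset\Omega_y}\max\bigl(f(r,y),f(r+t,y)\bigr).
\]
The operation $R_2$ is defined in the same way with the axes exchanged.

The function $R_1f$ is continuous. It is convex, being a partial minimum of a convex function on a convex set. The sublevel sets of $f(\cdot,y)$ are segments, so $R_1f(t,y)\le c$ if and only if the segment $\{f(\cdot,y)\le c\}$ is nonempty and has length at least $t$. Thus $R_1f(\cdot,y)$ is the nondecreasing rearrangement of $f(\cdot,y)$. In particular $R_1$ preserves the integral, the maximum and the minimum, and
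\begin{equation}\label{eq:min}
R_2R_1f(0,0)=\min f .
\end{equation}
It is clear from the definition that $R_1$ does not increase uniform distances.

The next lemma is a parametric version of the planar maps of Traynor \cite{Tr} and Schlenk \cite[Section 3.1]{Sch}. The same choice of nested discs is made in \cite[Section 2]{OA}.

\begin{lem}\label{lem:planar}
Let $Y$ be a segment on which $\ell>0$, and let $0<\lambda<1$, $\eta>0$. There are a smooth function $L$ on $Y$ with $\lambda\ell<L<\ell$ and a smooth family of symplectic embeddings
\[
e_y=(r_y,q_y):D(L(y))\to\Int\Omega_y\times(0,1),\qquad y\in Y,
\]
such that $f(r_y(z),y)\le R_1f(\pi|z|^2,y)+\eta$.
\end{lem}
\begin{proof}
Take any smooth $L$ with $\lambda\ell<L<\ell$. Put $t_j=jL/J$, where $J$ is so large that $R_1f(t_j,y)\le R_1f(t_{j-1},y)+\eta/2$ for all $y\in Y$ and $1\le j\le J$. We first find segments $I_j(y)$ of length $t_j(y)$ such that
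\begin{equation}\label{eq:nested}
I_j\subset\Int I_{j+1},\qquad I_J\subset\Int\Omega_y,\qquad f(\cdot,y)<R_1f(t_j,y)+\eta/2\ \text{ on }I_j .
\end{equation}
For one value of $y$, choose nested segments of these lengths in the nested sublevel sets $\{f(\cdot,y)\le R_1f(t_j,y)\}$. Then move their midpoints by the same small fraction of the way to the midpoint of $\Omega_y$. The conditions \eqref{eq:nested} are convex in the midpoints and open in $y$. So a partition of unity gives a solution which is smooth in $y$.

Choose $\eps>0$ so small that, for all $j$ and $y$, the dilation of $I_j$ by $1+\eps$ about its midpoint still lies in $\Int I_{j+1}$ (in $\Int\Omega_y$ for $j=J$) and still satisfies the inequality in \eqref{eq:nested}. Choose numbers $(1+\eps)^{-1}<b_1<\dots<b_J<1$. Let $E$ be a smooth convex disc in the square $[-\frac12,\frac12]^2$, of area $|E|$. Stretch $E$ horizontally by $t_j/(b_j|E|)$ and vertically by $b_j$, and move the origin to the point with coordinates (midpoint of $I_j$, $\frac12$). We get a disc $E_j(y)$ of area $t_j$. If $E$ is close enough to the square, then $E_j\subset\Int E_{j+1}$, and $E_j$ lies in the product of the dilated $I_j$ with $(0,1)$.

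Reparametrizing the rays from the centre of $E_1$, we get orientation-preserving diffeomorphisms $D(L)\to E_J$ which are smooth in $y$ and take $D(t_j)$ onto $E_j$. The pulled back area form differs from the standard one by an exact form $\dd\gamma$, with $\gamma$ smooth in $y$. The integral of $\gamma$ over each circle $\partial D(t_j)$ is zero. After subtracting a differential we may assume that $\gamma$ restricts to zero on these circles. Then the Moser field is tangent to them, and its flow corrects our maps to symplectic maps $e_y$ with $e_y(D(t_j))=E_j$. If $t_{j-1}\le\pi|z|^2\le t_j$, then
\[
f(r_y(z),y)<R_1f(t_j,y)+\eta/2\le R_1f(\pi|z|^2,y)+\eta.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:lift}
Discs are simply connected, so the map $e(z,y)=e_y(z)$ satisfies $e^*(\dd r\wedge\dd q)=\omega_0+\dd g\wedge\dd y$ for some smooth function $g(z,y)$. Hence
\[
(z,y,\theta)\mapsto\bigl(e_y(z),\,y,\,\theta+g(z,y)\bigr)
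\]
is an embedding which pulls $\dd r\wedge\dd q+\dd y\wedge\dd\theta$ back to $\omega_0+\dd y\wedge\dd\theta$. Here $(y,\theta)$ may be coordinates on $\RR\times\RR/\ZZ$, or action-angle coordinates on $\CC$. In the second case the map rotates $\CC$ by the angle $2\pi g$, so it is smooth at the origin too.
\end{rem}

\begin{proof}[Proof of \ref{prop:corner}]
Put $f=-A$, $\Omega=R_2R_1\Delta$ and $A^*=-R_2R_1f$. Let $\ell(p_2)$ be the length of a horizontal chord of $\Delta$. The vertical chord of $R_1\Delta$ over $t\in[0,a]$ is $\{p_2:\ell(p_2)\ge t\}$. Its length is nonincreasing in $t$, is positive for $t<a$, and equals $b$ for $t=0$. So $\Omega$ is a corner containing $(a,0)$ and $(0,b)$. The function $A^*$ is continuous, concave and nonnegative, it has the same integral as $A$, and $A^*(0)=\max A$ by \eqref{eq:min}.

A compact subset of $M(V_\Omega,A^*)$ lies in $M(V_{\lambda\Omega},A^*-2\eta)$ for some $\lambda<1$ and $\eta>0$. So it suffices to find a symplectic embedding $z\mapsto(p,\theta)$ of $V_{\lambda\Omega}$ into $\Int\Delta\times\TT$ with
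\begin{equation}\label{eq:goal}
A(p)\ge A^*(\mu(z))-2\eta,
\end{equation}
and to multiply it by the identity of $\Sigma$.

Apply \ref{lem:planar} and \ref{rem:lift} to the function $R_1f$, with the axes exchanged and with the parameter $t=\pi|z_1|^2\in[0,\lambda a]$. We get an embedding $(z_1,z_2)\mapsto(z_1',p_2,\theta_2)$ of $\mu^{-1}(\lambda\Omega)$ with $|z_1'|=|z_1|$ and
\[
R_1f(t,p_2)\le-A^*(\mu(z))+\eta .
\]
The point $p_2$ lies in the interior of $\{\ell\ge t\}$. Since $\ell$ is concave and $t<a=\max\ell$, this gives $t<\ell(p_2)$. By compactness $t\le\lambda'\ell(p_2)$ on the whole image for some $\lambda'<1$, and $p_2$ stays in a segment interior to the projection of $\Delta$. Now apply \ref{lem:planar} and \ref{rem:lift} to $f$, with the parameter $p_2$. We get an embedding $(z_1',p_2,\theta_2)\mapsto(p_1,\theta_1,p_2,\theta_2')$ with $f(p)\le R_1f(t,p_2)+\eta$. The composition satisfies \eqref{eq:goal}.
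\end{proof}

\begin{rem}
The quantity $\min(a,b)$ appears in Ito's estimate of toric Seshadri constants \cite{It} and in the diamond embeddings of \cite{LMS}. The point of \ref{prop:corner} is that the whole function $A$ is carried along.
\end{rem}

\section{Packings over a punctured torus}\label{sec:packing}

In this section we follow \cite{OA}. The use of a punctured torus to circumvent nonsqueezing goes back to Polterovich and Guth \cite{Gu}.

Call a corner \emph{pointed} if each of the two coordinates attains its maximum on it at a single point. All Hamiltonians below have compact support.

\begin{lem}\label{lem:ham}
Let $f$ be a continuous convex function on a pointed corner $\Omega$, and let $\eta>0$. There is a Hamiltonian diffeomorphism $\psi$ of $V_\Omega$ with $f\circ\psi\le R_1f+\eta$. The same holds for $R_2$.
\end{lem}
\begin{proof}
Let $y_{\max}$ be the height of $\Omega$, so $\ell(y_{\max})=0$. By uniform continuity there are $\lambda<1$ and $0<y'<y''<y_{\max}$ such that
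\begin{equation}\label{eq:trivial}
\max f(\cdot,y)\le R_1f(t,y)+\eta\qquad\text{if }t\ge\lambda^2\ell(y)\text{ or }y\ge y'.
\end{equation}
Apply \ref{lem:planar} with $Y=[0,y'']$, and regard $(r,q)$ as action-angle coordinates on $\CC$. Choose a smooth function $\ell_0$ on $Y$ such that $\lambda\ell<\ell_0<\ell$ and the image of $e_y$ lies in $\Int D(\ell_0(y))$. Restrict $e_y$ to $D(\lambda\ell_0(y))$ and rescale by $\sqrt{\ell_0(y)}$. We get a path of symplectic embeddings $D(\lambda)\to\Int D(1)$.

The space of such embeddings is connected, so the path extends to a smooth path on $[-1,y'']$ which starts at the inclusion. The extended path is induced by a Hamiltonian isotopy of $\Int D(1)$; let $G_y$ be its Hamiltonian at time $y$. Take a smooth function $\kappa:Y\to[0,y''+1]$ equal to $y+1$ on $[0,y']$ and to $0$ near $y''$. The Hamiltonian
\[
\ell_0(y)\,\kappa(y)\,G_{s\kappa(y)-1}\bigl(z_1/\sqrt{\ell_0(y)}\bigr),\qquad y=\pi|z_2|^2,\quad 0\le s\le1,
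\]
extended by zero, has compact support in $V_\Omega$. Its time-one map $\psi$ preserves $y$, and acts on $z_1$ by $e_y$ when $y\le y'$ and $\pi|z_1|^2\le\lambda^2\ell(y)$. At these points the required inequality holds by \ref{lem:planar}, and at the others by \eqref{eq:trivial}.
\end{proof}

\begin{lem}\label{lem:comparison}
Let $P$ be a continuous concave function on a pointed corner $\Omega$. Suppose that $\int_\Omega P>0$, and that $P>0$ at all extreme points of $\Omega$ other than $0$. Then there are a smooth function $K$ on $\Omega$ and a Hamiltonian diffeomorphism $\psi$ of $V_\Omega$ such that
\[
K\circ\psi<K+P .
\]
\end{lem}
\begin{proof}
Put $R=R_2R_1$. For $0<\lambda<1$ the map $f\mapsto R(\lambda f-P)$ is a contraction of the complete metric space of continuous convex functions on $\Omega$. Let $f$ be its fixed point. Denoting mean values by a bar, we have $\bar f=-\bar P/(1-\lambda)$. By \eqref{eq:min} also $f(0)=\min f\le\bar f$.

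The convex function $\lambda f-P$ has the same maximum as $f$, and attains it at an extreme point $e$. If $e\ne0$, then $\max f\le\lambda\max f-P(e)$, so $\max f<0$. If $e=0$, then
\[
\max f\le-\lambda\bar P/(1-\lambda)-P(0),
\]
which is negative for $\lambda$ close to $1$. Fix such a $\lambda$ and put $K=\lambda f-P$. Then
\[
RK=f=K+P+(1-\lambda)f<K+P .
\]
Two applications of \ref{lem:ham} give $\psi_1,\psi_2$ with $K\circ\psi_1\circ\psi_2\le R_1K\circ\psi_2+\eta\le RK+2\eta$. For small $\eta$ the required inequality holds with a uniform margin, so we may replace $K$ by a smooth approximation.
\end{proof}

\begin{proof}[Proof of \ref{prop:packing}]
\emph{The choice of functions.} Put $h_i(r)=\max(c_i-r_1-r_2,0)$, so that $\int_\Omega h_i=c_i^3/6$. Let $\|\cdot\|$ be the gauge function of $\Omega$, and put
\[
\Omega'=\{r\in\RR^2_{\ge0}:\|r\|+\eps(r_1+r_2)\le1\},\qquad V=V_{\Omega'} .
\]
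This is a pointed corner. It lies in $\lambda\Omega$ for some $\lambda<1$, so $A^*\ge(1-\lambda)A^*(0)>0$ on it. For small $\eps$ the domain $V$ contains the closed $4$-balls of capacities $c_i$, and $\int_{\Omega'}(A^*-\sum h_i)>0$. In particular the $h_i$ vanish at the nonzero extreme points of $\Omega'$.

Choose $\delta>0$ so small that $A^*>3\delta$ on $\Omega'$ and the concave function $P=A^*-\sum h_i-3\delta$ has positive integral over $\Omega'$. Let $K$ and $\psi$ be given by \ref{lem:comparison}. Choose smooth functions $H$ and $g_i$ on $\Omega'$ with $A^*-2\delta<H<A^*-\delta$, $g_i>h_i$ and $\sum(g_i-h_i)<\delta$. Then $H>0$ and
\begin{equation}\label{eq:gap}
K\circ\psi<K+H-\sum g_i .
\end{equation}
We shall embed the balls into $M(V,H+\delta)\subset M(V_\Omega,A^*)$.

Put $S=\Sigma_\delta$ and $\gamma_0=\chi_0(\rho)\,\dd t$, where $\chi_0$ is nondecreasing, vanishes near $0$ and equals $1$ near $\delta$. The map $\rho\mapsto\rho+\chi_0(\rho)H$ identifies $\Int S\times V$, equipped with the form $\omega_0+\sigma+\dd(H\gamma_0)$, with $M(V,H+\delta)$.

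Identify $S$ with the torus $(\RR/\ZZ)^2$, with coordinates $(u,v)$, minus an open disc whose closure lies in $(\frac34,1)\times(\frac12,1)$. Choose the orientation so that $\sigma=\varsigma\,\dd u\wedge\dd v$ with $\varsigma>0$. For a form $\Lambda=\Lambda_1\dd u+\Lambda_2\dd v$ whose coefficients are functions on $S\times V$, put $\omega_\Lambda=\omega_0+\sigma+\dd\Lambda$. Then
\begin{equation}\label{eq:curvature}
\omega_\Lambda^3=3\bigl(\varsigma+\partial_u\Lambda_2-\partial_v\Lambda_1-\{\Lambda_1,\Lambda_2\}\bigr)\,\omega_0^2\wedge\dd u\wedge\dd v,
\end{equation}
where the Poisson bracket on $V$ is defined by $\{f,g\}\,\omega_0^2=2\,\dd f\wedge\dd g\wedge\omega_0$. So $\omega_\Lambda$ is symplectic whenever the \emph{curvature} $\partial_u\Lambda_2-\partial_v\Lambda_1-\{\Lambda_1,\Lambda_2\}$ is nonnegative.

\emph{A deformation of the form.} A \emph{step} on a segment will mean a smooth nondecreasing function equal to $0$ near the left end and to $1$ near the right end. Let $\beta(v)\ge0$ be a smooth function of integral $1$ which is positive exactly on $(0,\frac12)$. Let $\chi(u)$ be a step on $[\frac14,\frac34]$, extended by zero to $[0,\frac14]$.

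Choose a $1$-form $\gamma$ on $S$ which equals $\chi\beta\,\dd v$ for $0\le u\le\frac34$, is closed for $\frac34\le u\le1$, vanishes near $u=1$, and equals $\gamma_0$ near $\partial S$. It exists because the prescribed periods over the three boundary circles of the pair of pants $\{\frac34\le u\le1\}$ add up to zero.

Let $\psi_u$, $0\le u\le\frac14$, be a Hamiltonian isotopy from the identity to $\psi$, stationary near the ends. Let $G_u$ be the compactly supported functions on $V$ such that $\partial_u(f\circ\psi_u)=\{G_u,f\circ\psi_u\}$ for all $f$. Put $G_u=0$ for the other $u$.

Put $W^0=K+H-\sum g_i$ and $W^i=W^{i-1}+g_i$, and choose points $\frac12=u_0<\dots<u_n=\frac34$. Define functions $W_u$ on $V$ for $\frac14\le u\le\frac34$ as follows. On $[\frac14,\frac12]$ interpolate from $K\circ\psi$ to $W^0$ by a step. On $[u_{i-1},u_i]$ put $W_u=W^{i-1}+\chi_i(u)g_i$, where $\chi_i$ is a step. By \eqref{eq:gap} we have $\partial_uW_u\ge0$. The formulas
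\[
K_u=K\circ\psi_u\ \text{ on }[0,\tfrac14],\qquad K_u=W_u-\chi(u)H\ \text{ on }[\tfrac14,\tfrac34],\qquad K_u=K\ \text{ on }[\tfrac34,1]
\]
define a smooth family of functions on $V$, periodic in $u$.

Consider the broken line of $1$-forms with vertices
\[
H\gamma_0,\qquad H\gamma,\qquad H\gamma+G_u\,\dd u,\qquad H\gamma+G_u\,\dd u+\beta K_u\,\dd v .
\]
The curvature is nonnegative along it. On the first segment this holds since $\dd\gamma_0\ge0$ and $\dd\gamma\ge0$. On the second the curvature does not change, since $G_u$ is independent of $v$ and $\gamma=0$ where $G_u\ne0$. On the third segment, with parameter $s\in[0,1]$, the curvature is
\begin{itemize}
\item $s\beta\,(\partial_uK_u-\{G_u,K_u\})=0$ for $0\le u\le\frac14$;
\item $\beta\,\bigl((1-s)\chi'H+s\,\partial_uW_u\bigr)\ge0$ for $\frac14\le u\le\frac34$;
\item zero for $\frac34\le u\le1$, since $\gamma$ and $\beta\,\dd v$ are closed there and $\{H,K\}=0$.
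\end{itemize}

On each segment define the Moser field $Y$ by $\iota_Y\omega_\Lambda=-\partial_s\Lambda$. It vanishes near $\partial S\times V$. Outside a compact torus-invariant subset of $V$ the coefficients of $\Lambda$ depend on $z$ only through $\mu$. There the contraction of $\omega_\Lambda$ with the $k$-th generator of the torus action is $-\dd\mu_k$, while $\partial_s\Lambda$ vanishes on this generator. So $Y$ preserves $\mu$ there, and its flow is complete. Hence $M(V,H+\delta)$ is symplectomorphic to $(\Int S\times V,\omega_\Lambda)$, where $\Lambda$ is the last vertex.

\emph{The balls.} Consider the disjoint open sets $U_i=(u_{i-1},u_i)\times(0,\frac12)\times V$. On $U_i$ put
\[
q=\int_0^v\beta,\qquad r=\frac1{\beta(v)}\int_{u_{i-1}}^u\varsigma\,\dd u+\chi_i(u)g_i .
\]
The function $q$ increases from $0$ to $1$ with $v$. The function $r$ strictly increases with $u$, from $0$ to a value greater than $g_i$. Since $\Lambda=W_u\,\dd q$ on $U_i$, we have
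\[
\omega_\Lambda=\omega_0+\dd W^{i-1}\wedge\dd q+\dd r\wedge\dd q .
\]
The function $W^{i-1}$ depends only on $\mu$. The coordinates $z_k\exp(2\pi\sqrt{-1}\,q\,\partial W^{i-1}/\partial\mu_k)$ have the same moments as the $z_k$, and in them the sum of the first two terms is the standard form. So $U_i$ contains a symplectic copy of
\[
\{(z,r,q)\in V\times\RR^2:\ 0<r<g_i(z),\ 0<q<1\}
\]
with the product form. Take $0<\eta<\min(g_i-h_i)$. Lemma~\ref{lem:planar} for the function $f=r$ on a long rectangle gives an embedding $e:D(c_i)\to(0,\infty)\times(0,1)$ with $r(e(z_3))\le\pi|z_3|^2+\eta$. A point $(z,z_3)\in B(c_i)$ satisfies $z\in V$ and $\pi|z_3|^2\le h_i(z)$. Therefore $(z,z_3)\mapsto(z,e(z_3))$ embeds $B(c_i)$ into $U_i$.
\end{proof}

\section{The description of the degenerations}\label{sec:answer}

In this section $x_j$ denotes a variable of weight $(j,0)$, and $u$ a variable of weight $(0,1)$. Thus $x_0,x_1,u$ play the role of $y_0,y_1,y_2$ in Definition~\ref{def:degeneration}. The variable $u$ is present even when it does not occur in the equations. The weights of any other variables are given in the table.

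The last column lists a lower bound for $a$, and the value of $b$. In row I we assume $k\ge4$. In row II the integers $m,l\ge2$ satisfy
\begin{equation}\label{eq:ml}
k\le3m\le2k-2l .
\end{equation}

\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|l|l|c|}
\hline
 & type & equations & other weights & $(a,b)$\\ \hline\hline
I & $(k)$ & $x_0x_2^{k-1}+x_1^{k-1}v+x_0^{k-2}v^2$ & $v:(k-1,0)$ & $(k-1,1)$\\ \hline
II & $(k)$ & $x_0^{k-3}x_m^3+x_1^{k-l}u^{l-1}v$ & $v:(3m-k+l,1-l)$ & $(m,l)$\\
 & & $\quad+\,x_0^{3m-k}x_1^{2k-2l-3m}u^{2l-2}v^2$ & & \\ \hline
III & $(3,2)$ & $x_0x_4-x_1x_3,\quad x_2^3+x_1^2x_4+x_0x_3^2$ & & $(4,1)$\\ \hline
IV & $(3,3)$ & $x_1^3-x_0^2x_3,\quad x_4^3+x_3^2x_6+x_0x_6^2$ & & $(6,1)$\\ \hline
V & $(2,2,2)$ & $x_0x_5-x_1x_4,\quad x_0x_4-x_1x_3-x_2^2,$ & & $(5,1)$\\
 & & $x_1x_5-x_2x_4-x_3^2$ & & \\ \hline
VI & $(5,2)$ & $x_0x_2-x_1^2,\quad x_2v^2w^2+x_0^3x_1v+x_0u^3w$ & $v:(-1,2)$, $w:(0,-1)$ & $(7/3,3)$\\ \hline
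VII & $(3,3)$ & $x_2^3-x_3uv,\quad x_1^3+x_0uv+x_0^2x_3$ & $v:(3,-1)$ & $(3,2)$\\ \hline
\end{tabular}
\end{center}

\begin{lem}\label{lem:table}
Every row of the table is a degeneration of positive genus.
\end{lem}
\begin{proof}
Condition (a) and the last column are read off from the weights, using the chord on the horizontal axis. In row VI this chord is $[-\frac13,2]$.

To check (c), put $x_0=x_1=u=1$. All equations but one then express one variable as a polynomial in the remaining ones. What is left is the plane curve
\begin{itemize}
\item $x^{k-1}+y+y^2=0$ in row I;
\item $x^3+y+y^2=0$ in rows II, III, IV and VII;
\item $y^2=(1-x)(y+x^2)$ in row V;
\item $x^2y^2+x+y=0$ in row VI.
\end{itemize}
Each equation is quadratic in $y$, with discriminant $1-4x^{k-1}$, $1-4x^3$, $(1-x)(1-x+4x^2)$ and $1-4x^3$ respectively. These polynomials have simple roots and degree at least $3$. So $C$ is smooth, connected and of positive genus.

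It remains to check (b). In rows I and II no variable divides the equation. In rows IV and VII forgetting the two variables whose cubes occur gives a finite map $X_0\to\PP^3$, which sends the coordinate hyperplanes into surfaces. In row III the same holds for the finite map to the quadric threefold $\{x_0x_4=x_1x_3\}$ that forgets $x_2$.

In row VI the coordinate hyperplanes cut the quadric along the irreducible threefolds $\{x_0=x_1=0\}$, $\{x_1=x_2=0\}$, $\{u=0\}$, $\{v=0\}$ and $\{w=0\}$. The quintic vanishes on none of them.

In row V the scheme $X_0$ is a cone over a subscheme of $\PP^5$, and we must show that the latter meets the coordinate hyperplanes in curves. If $x_0x_5=x_1x_4=0$, then one of $x_0,x_5$ and one of $x_1,x_4$ vanish. In each of the four cases $x_2$ and $x_3$ are integral over the two remaining variables, so we get a curve. Otherwise we may normalize $x_0=x_1=1$ by the action of $\CC^*$. The plane cubic above has finitely many points with $x_2x_3=0$, so we get finitely many orbits.
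\end{proof}

\begin{lem}\label{lem:cover}
Suppose that a type has a degeneration of positive genus with invariants $(a,b)$, and add one more degree $k$ to it. The new type has degenerations of positive genus with invariants $(ka,b)$ and $(a,kb)$.
\end{lem}
\begin{proof}
Add a variable $t$ and the equation $t^k=y_1y_0^{k-1}$. Multiply the first coordinates of all the old weights by $k$, give $t$ the weight $(1,0)$, and let $t$ play the role of $y_1$. Putting $y_0=t=y_2=1$ gives $y_1=1$, so the curve $C$ does not change. The projection to the old $X_0$ is finite and maps the coordinate hyperplanes into coordinate hyperplanes, which gives (b). The polygon is stretched horizontally by $k$. For the second degeneration use $t^k=y_2y_0^{k-1}$ and the second coordinates.
\end{proof}

\begin{lem}\label{lem:long}
A nonempty type of degree $e$, other than $(2)$, $(3)$ and $(2,2)$, has a degeneration of positive genus with $a^3\ge e^2$ and $b=1$.
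\end{lem}
\begin{proof}
Such a type contains the type of one of the rows I, III, IV, V. For these rows the inequality reads $(k-1)^3\ge k^2$, $4^3\ge6^2$, $6^3\ge9^2$ and $5^3\ge8^2$. Add the other degrees by \ref{lem:cover}, multiplying $a$ each time.
\end{proof}

\begin{proof}[Proof of \ref{prop:existence}]
For the types \eqref{eq:exceptional} use row VII, and rows III and V with the height doubled by \ref{lem:cover}. For the other types let $k$ be the largest of the $d_i$.

\emph{Case $k\le d^{2/3}$.} Some of the $d_i$ have a product between $d^{1/3}$ and $d^{2/3}$. Indeed, take $k$ itself if $k\ge d^{1/3}$, and otherwise multiply the degrees one by one until the product reaches $d^{1/3}$. So the type splits into two parts, of degrees $e$ and $f$, with $d^{1/3}\le f\le e$.

If \ref{lem:long} applies to the first part, add the degrees of the second part by \ref{lem:cover}, multiplying $b$ each time. We get $a^3\ge e^2\ge d$ and $b^3=f^3\ge d$. If it does not apply, then the whole type is one of
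\[
(2,2),\quad(3,2),\quad(2,2,2),\quad(3,3),\quad(3,2,2),\quad(2,2,2,2),\quad(4,2,2).
\]
All but the last are Fano or belong to \eqref{eq:exceptional}. For $(4,2,2)$ take $(4)$ as the first part.

\emph{Case $k>d^{2/3}$.} Here $d=ke$ with $e^2<k$. Since the type is not Fano, $k\ge5$.

For $k\ge8$ the numbers $m=l=\lceil k/3\rceil$ satisfy \eqref{eq:ml}. Use row II and add the other degrees by \ref{lem:cover} in any way. The size is at least $m$. If $k=8$, then $m^3=27>16\ge d$. If $k\ge9$, then $m^3\ge k^3/27\ge k^{3/2}>d$.

For $k=5,6,7$ the type is $(k)$ or $(k,2)$. Row II with $(m,l)=(2,2)$, $(2,3)$, $(3,2)$ respectively has size at least $2$, which is enough for the type $(k)$. Doubling the smaller entry by \ref{lem:cover} gives size at least $3$ for $(6,2)$ and $(7,2)$. For $(5,2)$ use row VI, since $(7/3)^3>10$.
\end{proof}

\begin{ex}
The quintic degenerates to
\[
x_0^2x_2^3+x_1^3uv+x_0u^2v^2=0 .
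\]
The polygon $\Delta$ has vertices $(0,0)$, $(0,1)$, $(2,0)$, $(3,-1)$, so $a=b=2>5^{1/3}$. The curve $C$ is the elliptic curve $x_2^3+v+v^2=0$ with three punctures, at which $(x_2,v)$ has orders $(1,3)$, $(1,0)$ and $(-2,-3)$. By \eqref{eq:area}
\[
A(p_1,0)=p_1-\max(p_1-1,0)-\max(2p_1-3,0),\qquad0\le p_1\le2 .
\]
The region under this graph is a trapezoid of area $5/4$. The region under the graph of $A$ is the bipyramid over the trapezoid with apexes $(0,1,0)$ and $(3,-1,0)$. Its volume is $5/6$, in agreement with \ref{prop:area}.
\end{ex}

\section{Some applications}\label{sec:applications}

\begin{cor}
The threefolds of Theorem~\ref{thm:main}(1) have Gromov width $d^{1/3}$. In particular this holds for every smooth hypersurface of degree $d\ge5$ in $\PP^4$.
\end{cor}

\begin{cor}
For every $n\ge2$, every smooth non-Fano complete intersection threefold can be filled by $n$ equal balls up to an arbitrarily small volume.
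\end{cor}
\begin{proof}
The types \eqref{eq:exceptional} have $d\le16$, so $nc^3<d$ implies $c<2$.
\end{proof}

\begin{rem}\label{rem:seshadri}
The largest balls in the quintic do not come from K\"ahler forms on its blowups. Blow up any point of any smooth quintic, and let $H$ and $E$ be the hyperplane class and the exceptional divisor. The tangent hyperplane shows that $H-2E$ is effective. If $H-cE$ is nef, then $(H-cE)^2(H-2E)=5-2c^2\ge0$. So the Seshadri constant is at most $\sqrt{5/2}<1.59$, while the Gromov width is $5^{1/3}>1.70$.
\end{rem}

The criterion also solves the packing problem for two Fano threefolds.

\begin{prop}
Let $X$ have type $(3)$ or $(2,2)$. Then $\bigsqcup B(c_i)$ embeds into $X$ if and only if all $c_i<1$ and $\sum c_i^3<d$.
\end{prop}
\begin{proof}
The Gromov--Witten number of lines through a point of $X$ is $6$ or $4$ respectively. By Gromov's argument \cite{Gr} the width of $X$ is at most $1$, so the conditions are necessary. For sufficiency take a smooth plane cubic, or a smooth intersection of two quadrics in $\PP^3$, in variables of weight $(0,0)$. Add two variables of weights $(1,0)$ and $(0,1)$. This is a degeneration of positive genus and size $1$, and \ref{thm:criterion} applies.
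\end{proof}

\section{Generalizations}\label{sec:generalizations}

We do not know whether the restriction $c_i<2$ can be removed for the types \eqref{eq:exceptional}. Our polygons for them have height $2$, so we only obtain that their Gromov widths lie between $2$ and $9^{1/3}$, $12^{1/3}$, $16^{1/3}$ respectively. Degenerations in weighted projective spaces have rational polygons, and these may be wider. The Fano types $(4)$, $(3,2)$ and $(2,2,2)$ are also left open: rows I, III and V treat only the balls of capacity less than $1$.

Definition~\ref{def:degeneration} makes sense in any dimension, with a torus of dimension one less than that of $X$, and also for complete intersections in other toric varieties. The difficulty in both directions is to find degenerations of sufficient size.

\begin{thebibliography}{99}

\bibitem{Ba} A.~Banyaga, \emph{Formes-volume sur les vari\'et\'es \`a bord}, Enseign. Math. (2) \textbf{20} (1974), 127--131.

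\bibitem{Bi} P.~Biran, \emph{A stability property of symplectic packing}, Invent. Math. \textbf{136} (1999), 123--155.

\bibitem{BH} O.~Buse, R.~Hind, \emph{Ellipsoid embeddings and symplectic packing stability}, Compos. Math. \textbf{149} (2013), 889--902.

\bibitem{EV} M.~Entov, M.~Verbitsky, \emph{Unobstructed symplectic packing for tori and hyperk\"ahler manifolds}, J. Topol. Anal. \textbf{8} (2016), 589--626; arXiv:1412.7183.

\bibitem{Fu} W.~Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Studies 131, Princeton University Press, 1993.

\bibitem{Gr} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{Gu} L.~Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. \textbf{172} (2008), 477--489.

\bibitem{IS} N.~Ilten, H.~S\"u\ss, \emph{Polarized complexity-1 $T$-varieties}, Michigan Math. J. \textbf{60} (2011), 561--578.

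\bibitem{It} A.~Ito, \emph{Seshadri constants via toric degenerations}, J. Reine Angew. Math. \textbf{695} (2014), 151--174; arXiv:1202.6664.

\bibitem{Ka} K.~Kaveh, \emph{Toric degenerations and symplectic geometry of smooth projective varieties}, J. Lond. Math. Soc. (2) \textbf{99} (2019), 377--402; arXiv:1508.00316.

\bibitem{LMS} J.~Latschev, D.~McDuff, F.~Schlenk, \emph{The Gromov width of 4-dimensional tori}, Geom. Topol. \textbf{17} (2013), 2813--2853.

\bibitem{MP} D.~McDuff, L.~Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. \textbf{115} (1994), 405--434.

\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{OA} OpenAI, \emph{Symplectic ball packings in higher dimensions}, preprint, September 23, 2026, \url{https://github.com/openai/math}.

\bibitem{Sch} F.~Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter Expositions in Mathematics 40, 2005.

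\bibitem{SY} K.~Siegel, Y.~Yao, \emph{On symplectic packing problems in higher dimensions}, Math. Ann. (2025).

\bibitem{Tr} L.~Traynor, \emph{Symplectic packing constructions}, J. Differential Geom. \textbf{42} (1995), 411--429.

\end{thebibliography}

\end{document}
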